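\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}

\newcommand{\setC}{\mathbb{C}}
\newcommand{\setR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\spu}{\mathfrak{sp}_1}
\newcommand{\hC}{\hat{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{On parabolic geometries and quaternionic K\"ahler metrics}
\author{Claude}
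\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which real analytic parabolic geometries are the conformal infinity of a quaternionic K\"ahler metric modelled on a noncompact Wolf space of any rank, and show that the analytic filling is unique near the boundary. In particular, every real analytic $(2,3,5)$ distribution bounds a metric asymptotic to $G_2/SO_4$. The proof rests on an explicit degeneration of the twistor lines.
\end{abstract}
\maketitle

\section*{Introduction}

The Dirichlet problem at infinity for quaternionic K\"ahler metrics originates with LeBrun \cite{LeB82}. He solved it in dimension 4, near the boundary and for real analytic data, when the model is real hyperbolic space. The other models of rank one are also understood. The complex hyperbolic plane was treated by Biquard \cite{Biq07}, and quaternionic hyperbolic space by Biquard \cite{Biq00} and, in dimension 8, by Duchemin \cite{Duc06}, who found an integrability condition on the boundary.

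All the other noncompact Wolf spaces have higher rank. Biquard and Mazzeo \cite{BM06} proposed to regard parabolic geometries as conformal infinities of Einstein metrics modelled on symmetric spaces of any rank, and they solved the deformation problem for products of two spaces of rank one \cite{BM11}. For quaternionic K\"ahler metrics, the only construction in higher rank from a curved parabolic geometry that we know of is LeBrun's \cite{LeB89}, which starts from a conformal structure of signature $(3,n-1)$. Which parabolic geometries bound a quaternionic K\"ahler metric, and do they determine it? We answer this question near the boundary, for real analytic data, for all Wolf spaces and all parabolic subgroups.

Let $G/K$ be a noncompact Wolf space of dimension $4n\geq 8$, with $G$ connected and adjoint. Write $\fg=\fk\oplus\fs$, and let $\spu\subset\fk$ be the ideal defining the quaternionic structure. A parabolic subgroup $P$ gives a grading $\fg=\fg_{-k}\oplus\dots\oplus\fg_k$ by the eigenvalues of an element $E\in\fs$, with $\fp=\fg_{\geq0}$. Let $G_0$ be the centralizer of $E$, and put
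$$K_0=K\cap G_0,\qquad \fn=\fg_{<0},\qquad \fr=\fn\oplus\fg_0,\qquad R=\exp(\fn)G_0 .$$
Then $G/K=R/K_0$. If $\omega$ is the Maurer--Cartan form of $R$ and $\omega_\fs$ its projection on $\fs$, the symmetric metric is
\begin{equation}\label{eq:g0}
g_0=|\omega_\fs|^2 ,
\end{equation}
and the quaternionic structure $\cQ_0$ is given by the action of $\spu$ on $\fs$.

This description has a curved version. A \emph{flag structure} of type $(G,P)$ on a manifold $X$ consists of a filtration $T^{-1}\subset\dots\subset T^{-k}=TX$ compatible with brackets, and a principal $G_0$-bundle $\cF$ of graded Lie algebra isomorphisms $\fn\to\operatorname{gr}T_xX$. For our groups this is equivalent to a regular normal parabolic geometry \cite[\S3.1]{CS09}. We assume everything real analytic. A splitting of the filtration and a connection on $\cF$ give a coframe $\omega:T\cF\to\fr$, hence a pair $(g_0,\cQ_0)$ on the $4n$-manifold $M=\cF/K_0$. Choose a $K_0$-invariant function $\rho>0$ with $\rho(ue^{tE})=e^{-t}\rho(u)$, and attach to $\cF$ and $M$ the boundary $\{\rho=0\}$. In rank one $\partial M=X$. In general $\partial M$ fibres over $X$, with fibre the symmetric space $G_0/K_0\exp(\setR E)$.

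A \emph{filling} of $X$ is a Riemannian quaternionic K\"ahler structure $(g,\cQ)$ on $M$ near $\partial M$, whose components in the coframe $\omega$ extend smoothly to the boundary and satisfy
\begin{equation}\label{eq:asymp}
g=g_0+O(\rho),\qquad \cQ=\cQ_0+O(\rho).
\end{equation}
It is \emph{analytic} if these components are real analytic up to the boundary. Other choices of splitting and connection multiply $\omega$ by an analytic matrix $1+O(\rho)$, so these notions depend only on the flag structure. Estimates are understood locally uniformly along $\partial M$.

The obstruction to filling is a condition on the cotangent bundle of $X$. Let $\cO\subset\fg^\setC$ be the minimal nilpotent orbit, which has dimension $2n+2$, and set
\begin{align*}
\text{(a)}\quad Y&=\cO\cap\fg_k^\setC &&\text{if }\dim\fg_k>1,\\
\text{(b)}\quad Y&=\cO\cap(\fg_k\oplus\fg_{k-1})^\setC &&\text{if }\dim\fg_k=1.
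\end{align*}
Through the Killing form, $\cY=\cF\times_{G_0}Y$ is a bundle of cones in $T^*X\otimes\setC$, independent of the splitting. We call the flag structure \emph{integrable} if the Liouville form $\lambda$ satisfies
\begin{equation}\label{eq:int}
(d\lambda)^{n+2}=0\quad\text{on the smooth part of }\cY .
\end{equation}

\begin{theo}\label{th:main}
A real analytic flag structure of type $(G,P)$ admits a filling if and only if it is integrable. In that case it admits an analytic filling. Two analytic fillings are isometric near the boundary, by a map $\psi$ such that $d_{g_0}(m,\psi(m))=O(\rho)$. The analytic filling is locally symmetric if and only if the flag structure is locally isomorphic to that of $G/P$.
\end{theo}

The theorem is local near the boundary. We say nothing about completeness, nor about uniqueness among fillings which are only smooth.

Condition \eqref{eq:int} is often automatic. In the next statement, the structures are given the orientations needed to reduce their structure group to $G_0$.

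\begin{coro}\label{co:ex}
Each of the following real analytic structures has a unique analytic filling, modelled on the space indicated:
\begin{enumerate}
\item a distribution with growth vector $(2,3,5)$, with model $G_2/SO_4$;
\item a distribution with growth vector $(3,6)$, with model $SO_{4,3}/SO_4SO_3$;
\item a CR manifold of dimension $2n+1\geq5$ with Levi form of signature $(1,n-1)$, with model $SU_{2,n}/S(U_2U_n)$;
\item a conformal structure of signature $(3,n-1)$, with model $SO_{4,n}/SO_4SO_n$.
\end{enumerate}
A partially integrable almost CR structure of signature $(1,n-1)$ has a filling only if it is a CR structure.
\end{coro}

The fourth case is the one in which LeBrun constructed a metric. The boundary of main interest in the programme of Biquard and Mazzeo is the Furstenberg boundary, and there the answer is as follows.

\begin{coro}\label{co:fur}
Suppose that $G/K$ has rank at least two and that $P$ is minimal. If $\fg\neq\mathfrak{su}_{2,2}$, every real analytic flag structure of type $(G,P)$ has a unique analytic filling. If $\fg=\mathfrak{su}_{2,2}$, this holds if and only if the single scalar equation \eqref{eq:su22} is satisfied.
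\end{coro}

For $G_2$ the asymptotics are uniform in the Weyl chamber. When $P$ is the Borel subgroup, $M\simeq X\times(0,\infty)^2$, with coordinates $\rho_i=e^{-\alpha_i}$ given by the simple roots.

\begin{theo}\label{th:corner}
Let $X^6$ be compact, with a real analytic flag structure modelled on the Furstenberg boundary of $G_2/SO_4$. Then $X$ has a filling defined on $X\times(0,r)^2$ for some $r>0$, analytic up to the corner, with $g=g_0+O(\rho_1+\rho_2)$.
\end{theo}

The proofs are twistorial. The twistor space is pulled back from the space of leaves of $\ker d\lambda$. For a $(2,3,5)$ distribution this is the contact manifold of abnormal extremals studied in \cite{AZ06,HT24}. In case (b) the twistor lines tend at infinity to a pair of lines, possibly equal, and two conjugate leaf spaces have to be glued. This gluing, and the comparison with the model by dilations, are techniques of \cite{Biq07}. Nodal conics and dilations are also used by Ye \cite{Ye26} to study the curvature of the space of conics of a complex contact manifold. Here we never form the leaf spaces. We construct a homotopy from the twistor lines to their limit, which gives both existence and uniqueness.

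The article is organized as follows. Sections \ref{sec:model} and \ref{sec:deg} concern the symmetric space and the degeneration of its twistor lines. The twistor space is constructed in section \ref{sec:tw}, its rational curves in section \ref{sec:curves}, and the metric in section \ref{sec:inv}. Section \ref{sec:uniq} completes the proof of theorem \ref{th:main}, and section \ref{sec:ex} contains the applications.

\section{The twistor space of the symmetric space}\label{sec:model}

We write $\langle\cdot,\cdot\rangle$ for the Killing form and $z_j$ for the component of $z\in\fg^\setC$ in $\fg_j^\setC$. The \emph{degree} of $z$ is the largest $j$ with $z_j\neq0$. Since $\cO\cup\{0\}$ is a closed cone, the highest and lowest nonzero components of an element of $\cO$ belong to $\cO$. The formula $\vartheta([\xi,y])=\langle y,\xi\rangle$ defines a holomorphic 1-form on $\cO$, and $d\vartheta$ is symplectic.

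Let $\fv=\spu\otimes\setC$, let $\hC$ be the cone of its nonzero null vectors, and let $C=\hC/\setC^*$. Complex conjugation $\sigma$ acts on the conic $C$ without fixed points. We recall the following facts \cite{Wol65,Sal82,Swa91}. The cone $\hC$ lies in $\cO$. The map $R\times_{K_0}\hC\to\cO$, $(r,c)\mapsto\Ad_rc$, is a local diffeomorphism, and it pulls $\vartheta$ back to
\begin{equation}\label{eq:Theta0}
\Theta_0=\vartheta+\langle c,\omega\rangle .
\end{equation}
The quotient $R\times_{K_0}C$ is the twistor space of $G/K$, with contact form $\Theta_0$, and its fibres have normal bundle $\cO(1)^{2n}$. Finally, $\fs^\setC$ is a sum of 2-dimensional representations of $\fv$.

\subsubsection*{The cone $Y$}
By the Bruhat decomposition, $\cO\cap\fg_j^\setC$ is a union of $G_0^\setC$-orbits of long root vectors. One can take these roots dominant for $G_0^\setC$, and they are then highest weights of $\fg_j^\setC$. Let $\delta$ be the highest root. In case (a) it follows that $Y$ is the orbit of a root vector $e_\delta$. In case (b), $Y\cup\{0\}$ is the union of the $G_0^\setC$-translates of the planes $\langle e_\delta,e_{\delta-\alpha}\rangle$, where $\alpha$ is simple and $\delta-\alpha$ is a long root. There is at most one such $\alpha$, except for $\mathfrak{su}_{2,n}$, where there are two, exchanged by conjugation. The elements with $y_k\neq0$ and $y_{k-1}\neq0$ form one orbit for each $\alpha$, and they are dense.

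\begin{lemm}\label{lem:Y}
The form $\vartheta$ vanishes on $Y$. A flag structure is integrable if and only if the forms $\omega_y=\langle y,\omega\rangle$ on $\cF$ satisfy $(d\omega_y)^{n+2}=0$ for all $y\in Y$.
\end{lemm}
\begin{proof}
By density it suffices to consider a point $y$ of an open $G_0^\setC$-orbit in $Y$. There $T_yY=[\fg_0^\setC,y]$ and $\langle y,\fg_0\rangle=0$, which gives the first statement. The map $\cF\times\{y\}\to\cY$ pulls $\lambda$ back to $\omega_y$. Its complexified differential projects onto $(TX\otimes\setC)\oplus T^{1,0}Y$, and $d\lambda$ is a form on this space. This gives the second statement.
\end{proof}

In particular the flat structure is integrable, since there $\omega_y$ is a pull-back of $\vartheta$.

\subsubsection*{The position of the conic}
For $H\in\fv$, put $\xi(H)=2\sum_{j>0}jH_{-j}\in\fn^\setC$.

\begin{lemm}\label{lem:conic}
Let $c\in\hC$, and let $H\in\fv$ satisfy $[H,c]=2c$. In case (a), one has $c_k\neq0$ and
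$$[E+\xi(H),c]=kc .$$
In case (b), there is an element $J\in i\spu$, unique up to sign, which has degree $k$, and whose eigenvalues on $\fv$ are $0,\pm2$, the eigenvectors for $\pm2$ having degree $k-1$. If $c=c^++c^0+c^-$ is the decomposition into eigenvectors, and $\mu J$ is the component of $H$ along $J$, then
$$[E+\xi(H),c]=kc-\mu(c^+-c^-).$$
\end{lemm}
\begin{proof}
The vector $E+[H,E]$ lies in the $+1$ eigenspace of $\ad H$ on $\fs^\setC$, so it commutes with $c$. Now $[H,E]=\xi(H)-\sum_j|j|H_j$. The last sum lies in $\fk^\setC$, since the Cartan involution exchanges $\fg_j$ and $\fg_{-j}$. Let $BH$ be its orthogonal projection on $\fv$. Then $B$ is a symmetric endomorphism of $\fv$, and
\begin{equation}\label{eq:B}
[E+\xi(H),c]=[BH,c].
\end{equation}
If $c$ has degree at most $d$, the component of degree $d$ of the left side is $d\,c_d$. Applying this to $H$ and to $H+c$, we get
\begin{equation}\label{eq:Bk}
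[BH,c]_k=kc_k,\qquad [Bc,c]_k=0 .
\end{equation}
The projection $\pi:\fv\to\fg_k^\setC$ is real. It is nonzero: otherwise the component of degree $k$ would vanish on $\Ad_R\fv=\Ad_G\fv$, which spans $\fg^\setC$.

Suppose that $\pi$ has rank at least 2, so that we are in case (a). Its kernel is zero or a non-null line, so $c_k\neq0$. The vector $[Bc,c]$ lies in $\ker\pi\cap c^\perp$, which is zero except over at most two points of $C$. Hence $[Bc,c]=0$ for all $c$. Every null vector is thus an eigenvector, and $B$ is scalar. By \eqref{eq:Bk}, $B=k/2$.

Suppose that $\pi$ has rank 1. The line $\pi(\spu)$ is $K_0$-invariant and spanned by a real vector of $\cO\cap\fg_k^\setC$. Its stabilizer in $\fg_0$ is therefore parabolic, and together with $\fk_0$ it spans $\fg_0$. So the line is $\fg_0$-invariant. As $\fg_k$ is irreducible, we are in case (b). Take $J$ orthogonal to $\ker\pi$, and let $c_\pm\in\ker\pi$ be conjugate eigenvectors for $\pm2$. By \eqref{eq:Bk}, the quadratic form of the symmetric traceless operator $[B,\ad J]$ vanishes on $\hC$, so this operator is zero. Thus $BJ=b_1J$ and $Bc_\pm=b_2c_\pm$, and
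$$[BH,c]=2b_2c+2(b_1-b_2)\mu(c^+-c^-).$$
From \eqref{eq:Bk} we get $2b_2=k$. If $d<k$ is the degree of $c_+$, then \eqref{eq:B} with $(c,H)=(c_+,J)$ gives $2b_1=d$. Finally
$$[\fg^\setC,c_+]=[\fr^\setC,c_+]+[\fk^\setC,c_+]\subset\fg^\setC_{\leq d}+\setC J .$$
The centralizer of $\fg_1$ consists of the highest weight space $\fg_k$ alone, so $[\fg_1,c_+]$ contains an element of degree $d+1$. This forces $d+1=k$.
\end{proof}

In case (b), let $\ell_\pm$ be the plane spanned by $\fg_k^\setC$ and $(c_\pm)_{k-1}$. The two planes are conjugate, so their $G_0^\setC$-translates fill up $Y\cup\{0\}$.

\section{The degeneration of the twistor lines}\label{sec:deg}

As $\tau\to+\infty$, the conic $\Ad(e^{\tau E})C$ tends to a curve in $P(Y)$. In case (b) this curve is $P(\ell_+)\cup P(\ell_-)$. We need a smooth parametrization of this degeneration, in which each point moves along an orbit of $\exp\fn^\setC$. For $s\in[0,1]$, put
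$$\eps=\eps(s)=e^{1-1/s},\qquad\tau=-\log\eps .$$

\begin{lemm}\label{lem:deg}
There are smooth maps $y$, $\tilde c$, $\eta$ from $[0,1]\times\hC$ to $\cO$, $\fv$, $\fn^\setC$ respectively, equivariant under $K_0$ and $\sigma$, and homogeneous of degrees $1$, $1$, $0$ under $\setC^*$, such that:
\begin{enumerate}
\item $y(1,c)=c$ and $\partial_sy+[\eta,y]=0$;
\item for $s>0$, one has $\tilde c\in\hC$ and $y=\eps^{k-1}\Ad(e^{\tau E})\tilde c$;
\item at $s=0$, in case (a) one has $y\in Y$ and $\tilde c=0$, and in case (b) the map $y$ locally takes its values in one of the planes $\ell_\pm$.
\end{enumerate}
\end{lemm}
\begin{proof}
We choose $\tilde c$ and $H$ so that $c_\tau=\eps^{k-1}\tilde c$ satisfies
\begin{equation}\label{eq:flow}
[H,c_\tau]=2c_\tau,\qquad\partial_\tau c_\tau=-[E+\xi(H),c_\tau].
\end{equation}
Then $y=\Ad(e^{\tau E})c_\tau$ solves the equation in (1) with $\eta=\tau'\sum_{j>0}2j\eps^jH_{-j}$. This is smooth as soon as $\eps\tau'H$ is.

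In case (a), take $\tilde c=\eps c$, and let $H$ be the unique element of $i\spu$ with $[H,c]=2c$. Then \eqref{eq:flow} holds by lemma \ref{lem:conic}. Moreover $\eps\tau'=-\eps'$ and $y=\sum\eps^{k-j}c_j$, so $y(0,c)=c_k$.

In case (b), choose a smooth function $\chi_+:C\to[0,1]$, invariant under the rotations about $J$, equal to 1 near $[c_+]$, and with support disjoint from that of $\chi_-=\chi_+\circ\sigma$. Set
$$\eps_\pm=\eps\big(s+(1-s)\chi_\pm\big),\qquad m=\eps_+/\eps_-,\qquad a=\eps m,\qquad b=\eps/m .$$
Away from the support of $\chi_-$ we have $a=\eps_+$ and $b=\eps^2/\eps_+\leq\eps$, and symmetrically away from the support of $\chi_+$. Each derivative of $\log\eps_\pm$ is bounded by a power of $1/s$. Hence $a$, $b$ and $\eps\,\partial_s\log m$ are smooth up to $s=0$. Moreover $a=1$ near $[c_+]$ and $b=1$ near $[c_-]$.

Write $c^0=\gamma J$ and $\mu=\partial_\tau\log m$, and define
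$$\tilde c=ac^++\eps c^0+bc^-,\qquad H=\mu J+\gamma^{-1}\big((\mu-1)m\,c^++(\mu+1)m^{-1}c^-\big).$$
The nullity of $c$ reads $[c^-,c^+]=\gamma^2J$. It follows that $\tilde c$ is null and that $[H,\tilde c]=2\tilde c$. The second equation in \eqref{eq:flow} then follows from lemma \ref{lem:conic}. We have
$$\eps\tau'H=\eps\,(\partial_s\log m)\,J+\gamma^{-1}\big(c^+\partial_sa-c^-\partial_sb\big).$$
This is smooth, because $c^+/\gamma$ is singular only at $[c_+]$, near which $\partial_sa=0$, and similarly for $c^-/\gamma$. Finally
$$y=\sum_j\eps^{k-j}c^0_j+\sum_{j<k}\eps^{k-1-j}(ac^+_j+bc^-_j)$$
is smooth. At $s=0$ it equals $c_k+\eps(\chi_+)c^+_{k-1}+\eps(\chi_-)c^-_{k-1}$. This never vanishes, so it lies in $\cO$, and it satisfies (3).

The construction is unchanged if one replaces $J$ by $-J$ and exchanges the signs $\pm$. Since $K_0$ and $\sigma$ preserve the pair $\pm J$, it is equivariant.
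\end{proof}

\section{The twistor space}\label{sec:tw}

We return to an analytic flag structure. Let $V_\xi$, for $\xi\in\fr$, be the vector field on $\cF$ with $\omega(V_\xi)=\xi$. Let $\kappa=d\omega+\frac12[\omega,\omega]$, viewed as a function with values in $\operatorname{Hom}(\Lambda^2\fn,\fr)$. Since the frames in $\cF$ preserve brackets, $\kappa(\fg_{-i},\fg_{-j})\subset\fg_{>-i-j}$. For $\xi\in\fg_{-j}$, the field $\rho^{-j}V_\xi$ is invariant under $e^{tE}$. A component of $\kappa$ of homogeneity $h\geq1$ is $\rho^h$ times an invariant function. Therefore, if $\cB$ denotes the boundary of $\overline\cF$:

\smallskip
\noindent$(*)$ \emph{The fields $V_\xi$ and the function $\kappa$ are analytic on $\overline\cF$, and the $V_\xi$ are tangent to $\cB$. On $\cB$ one has $\kappa=0$, and $V_\xi=0$ for $\xi\in\fn$.}
\smallskip

Up to the end of section \ref{sec:inv}, this is all that we use about the boundary. We complexify $\overline\cF$ near $\cB$, and we shrink the neighbourhoods of $\cB$ whenever necessary.

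Suppose that $u_t$ solves $\omega(\partial_tu_t)=\zeta_t$, where the initial point and the path $\zeta_t\in\fr^\setC$ depend on parameters. If $W$ is a derivative with respect to the parameters, then $w=\omega(Wu_t)$ satisfies
\begin{equation}\label{eq:var}
\partial_tw=W\zeta-[\zeta,w]+\kappa(u_t)(\zeta,w).
\end{equation}
By $(*)$, the components of the pull-back of $\omega$ by such a map extend to $\cB$, and there they are the same as on the group $R^\setC$. If $\zeta$ takes its values in $\fn^\setC$, the points of $\cB$ do not move. So for an initial point near $\cB$ the solution exists on $[0,1]$ and stays near that point, even if $\zeta$ is large.

Let $U$ be a $K_0$-invariant neighbourhood of $\cB$ in $\overline\cF$. We call \emph{twistor form} a complex 1-form $\theta$ on the interior of $U\times\hC$ such that:
\begin{itemize}
\item[(i)] $\theta$ is $K_0$-basic, $\sigma^*\theta=\bar\theta$, and $\theta$ is homogeneous of degree one under $\setC^*$ and vanishes on its orbits;
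\item[(ii)] the components of $\theta$, with respect to $\omega$ and $T^*\hC$, extend smoothly to $\cB$, where they are those of the form $\Theta_0$ of \eqref{eq:Theta0};
\item[(iii)] $(d\theta)^{n+2}=0$.
\end{itemize}
It is \emph{analytic} if, for every $j$, its components are analytic functions of $u\in U$ with values in $C^j$ functions of $c$. We use the same conditions for forms on $[0,1]\times U\times\hC$, with $\Theta_0$ having no $ds$ component. Such a form is a \emph{homotopy} of twistor forms.

On $\cF^\setC\times\cO$, consider the $G_0$-basic holomorphic form
$$\Lambda=\vartheta+\langle y,\omega\rangle .$$
With the maps of lemma \ref{lem:deg}, define
$$S(s,u,c)=S_s(u,c)=\big(u_s,y(s,c)\big),\qquad u_1=u,\quad\omega(\partial_su_s)=\eta(s,c).$$

\begin{lemm}\label{lem:theta}
The form $S^*\Lambda$ satisfies (i) and (ii). If the flag structure is integrable, $\theta=S_0^*\Lambda$ is an analytic twistor form.
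\end{lemm}
\begin{proof}
Property (i) comes from the equivariance of $y$ and $\eta$. On the group $R^\setC$, the form $\Lambda$ is the pull-back of $\vartheta$ by $(r,y)\mapsto\Ad_ry$, and $\Ad_{r_s}y(s,c)=\Ad_rc$ by lemma \ref{lem:deg}. So in the model $S^*\Lambda=\Theta_0$. Property (ii) and the analyticity in $u$ now follow from \eqref{eq:var}.

The map $S_0$ takes its values in $\cF^\setC\times Y$ in case (a), and locally in $\cF^\setC\times\ell_\pm$ in case (b). There $\vartheta=0$, and $\Lambda$ is the pull-back of the holomorphic extension of $\lambda$. By density and analytic continuation, \eqref{eq:int} gives $(d\Lambda)^{n+2}=0$ on these manifolds, whence (iii).
\end{proof}

A twistor form $\theta$ descends to the interior of $\hat Z=U\times_{K_0}\hC$, which has real dimension $4n+4$. By (ii) and $(*)$, the form $(d\theta)^{n+1}\wedge(d\bar\theta)^{n+1}$ does not vanish near $\cB$. With (iii), this shows that $\ker d\theta$ is a subbundle of $T\hat Z\otimes\setC$ complementary to its conjugate. It is involutive because $d\theta$ is closed. So it is the bundle $T^{0,1}$ of a complex structure, for which $d\theta$ is holomorphic symplectic. If $\mathbf e$ is the holomorphic Euler field of $\hC$, then (i) gives
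$$i_{\mathbf e}d\theta=\theta,\qquad i_{\bar{\mathbf e}}d\theta=0 .$$
Thus $Z=\hat Z/\setC^*$ is a complex contact manifold of dimension $2n+1$, with real structure $\sigma$. It fibres over $M$, but the fibres are not yet holomorphic.

\section{The rational curves}\label{sec:curves}

Let $\fm=\fn\oplus(\fg_0\cap\fs)$, which is a $K_0$-invariant complement of $\fk_0$ in $\fr$. For $v$ in a small ball $D\subset\fm$, write $u\cdot v$ for the image of $u$ by the flow of $V_v$ at time one.

\begin{lemm}\label{lem:curves}
Let $\theta$ be an analytic twistor form. For $u$ near $\cB$, there is a unique small function $v_u:C\to\fm$, invariant under $\sigma$ and of mean value zero, such that $c\mapsto(u\cdot v_u(c),c)$ parametrizes a holomorphic curve in $Z$. It is $K_0$-equivariant, depends analytically on $u$ up to $\cB$, and vanishes for $u\in\cB$. Near $\cB$, every $\sigma$-invariant holomorphic curve sufficiently $C^2$-close to a fibre is one of these curves.
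\end{lemm}
\begin{proof}
Pull $\theta$ back by the chart $(v,c)\mapsto(u\cdot v,c)$. This gives a complex structure on $D\times C$ depending on $u$. By (ii) and \eqref{eq:var} it extends to $u\in\cB$, where it is the structure of the twistor space of $G/K$ in the chart $v\mapsto\exp(v)K$. Its coefficients are analytic in $(u,v)$ and smooth in $c$.

The graph of a small function $v:C\to\fm$ is holomorphic if and only if it solves a first order quasilinear equation $\mathcal E(u,v)=0$. Here $\mathcal E$ takes its values in the $(0,1)$-forms on $C$ with coefficients in the normal bundle of the model. The unknown enters only through the variable in which the coefficients are analytic, so $\mathcal E$ is an analytic map from $C^{j+1,1/2}$ to $C^{j,1/2}$, with $u$ as an analytic parameter.

For $u\in\cB$ we have $\mathcal E(u,0)=0$, and the linearization is the $\bar\partial$ operator of $\cO(1)^{2n}$. It is surjective. Its $\sigma$-invariant kernel has real dimension $4n$, so it consists of the constant functions, which correspond to the neighbouring fibres. Hence the linearization is an isomorphism from invariant functions of mean zero to invariant forms. The analytic implicit function theorem gives $v_u$. Elliptic regularity shows that the same solution works for every $j$, and uniqueness gives the equivariance.

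A $\sigma$-invariant curve close to the fibre over $u$ is the graph of a small invariant function in the chart at $u$. Replacing $u$ by $u\cdot w$ changes its mean value by $-w$, up to an error which is small in $C^1$ norm. So the mean value vanishes for some small $w$, and the last statement follows from uniqueness.
\end{proof}

\section{The inverse twistor transform}\label{sec:inv}

The metric is now given by the inverse twistor construction of \cite{LeB89}. We carry it out in terms of connections, in order to keep control at the boundary. A connection on $\cQ_0$ is given by a 1-form $A$ on $\cF$ with values in $\spu$. We put
$$\Theta_A=\vartheta+\langle c,A\rangle .$$
The form $\Theta_0$ corresponds to the projection $A_0$ of $\omega$ on $\spu$.

\begin{lemm}\label{lem:A}
Let $\theta$ be an analytic twistor form. There is a diffeomorphism $\Phi$ between neighbourhoods of $\cB\times\hC$, commuting with $K_0$, $\setC^*$ and $\sigma$, and equal to the identity on $\cB\times\hC$, such that $\Phi^*\theta=\Theta_A$. The components of $A-A_0$ are analytic up to $\cB$ and vanish on $\cB$.
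\end{lemm}
\begin{proof}
The map $\Gamma(u,c)=(u\cdot v_u(c),c)$ is a diffeomorphism near $\cB$. By \eqref{eq:var}, $\theta'=\Gamma^*\theta$ is an analytic twistor form, and its fibres $\{u\}\times\hC$ are complex submanifolds.

Such a fibre is the complement of the zero section in a holomorphic line bundle of degree $-2$ over a rational curve. The restriction $\theta'_u$ of $\theta'$ identifies this bundle with the cotangent bundle of the curve. Hence there is a map $\phi_u:\hC\to\hC$, commuting with $\setC^*$ and $\sigma$, such that $\phi_u^*\vartheta=\theta'_u$. It is unique up to $SO_3$. We normalize it by asking that its $L^2$-projection on the linear maps $\fv\to\fv$ be symmetric and positive.

The components of $\phi_u$ form a real basis, with standard Poisson brackets, of the space of holomorphic functions of degree one on the fibre. This space is the kernel of a surjective elliptic operator depending analytically on $u$. So $\phi_u$ is analytic in $u$. It is equivariant, and it is the identity for $u\in\cB$. Put $\phi(u,c)=(u,\phi_u(c))$ and $\Phi=\Gamma\circ\phi^{-1}$.

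The form $\theta''=\Phi^*\theta$ restricts to $\vartheta$ on the fibres, and the vectors of $T^{0,1}\hC$ lie in $\ker d\theta''$. Therefore $\theta''(V_\xi)$ is holomorphic on $\hC$. Being homogeneous of degree one, it is linear in $c$. Thus $\theta''=\Theta_A$, and (i) says that $A$ is a real connection. The last statement follows from
$$\langle\phi_u(c),A(V_\xi)\rangle=\theta'(V_\xi)-\vartheta(V_\xi\phi_u(c)),$$
evaluated at three points of $C$.
\end{proof}

Let $F$ be the curvature of $A$. In a gauge where $A$ vanishes at a given point, one has $d\Theta_A=d\vartheta+\langle c,F\rangle$ at that point. So (iii) is equivalent to
\begin{equation}\label{eq:F}
\langle c,F\rangle^{n+1}=0\quad\text{for all }c\in\hC .
\end{equation}
On $\cB$, the components $F_1,F_2,F_3$ of $F$ in an orthonormal basis of $\spu$ are a constant multiple of the K\"ahler forms of $(g_0,\cQ_0)$. In particular they are nondegenerate near $\cB$.

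We now use the linear algebra of \cite{HKLR87}. By \eqref{eq:F}, the kernels of $F_2\pm iF_3$ have dimension at least $2n$. So $I_1=F_2^{-1}F_3$ has square $-1$, and so have $I_2=F_3^{-1}F_1$ and $I_3=F_1^{-1}F_2$. As $I_1I_2I_3=1$, these endomorphisms span a quaternionic structure $\cQ$. The form $F_1I_1=F_2I_2=F_3I_3$ is symmetric and $\cQ$-Hermitian. A constant multiple $g$ of it equals $g_0$ on $\cB$, and is therefore positive nearby. The $F_i$ are a constant multiple of the K\"ahler forms of $(g,\cQ)$.

By the Bianchi identity, the 4-form $\sum F_i^2$ is closed and the $F_i$ generate a differential ideal. In dimension at least 8, these two properties imply that an almost quaternion-Hermitian structure is quaternionic K\"ahler \cite{Swa91}. Since $(g,\cQ)$ is an algebraic function of $F$, it is analytic up to $\cB$ and satisfies \eqref{eq:asymp}. Applying this to the form of lemma \ref{lem:theta}, we conclude that an integrable flag structure has an analytic filling.

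\section{The converse and uniqueness}\label{sec:uniq}

Let $(g,\cQ)$ be any filling. Identify $\cQ$ with $\cQ_0$ by polar decomposition of the orthogonal projection. By $(*)$ and the Koszul formula, the Levi-Civita connection induces a connection
$$A=A_0+\rho\,\mathbf a(\omega),$$
where $\mathbf a$ takes its values in $\operatorname{Hom}(\fr,\spu)$ and is smooth up to $\cB$. It is analytic if the filling is. The curvature of $A$ is a constant multiple of the K\"ahler forms \cite{Sal82}. So \eqref{eq:F} holds, $\Theta_A$ is a twistor form, and section \ref{sec:inv} recovers $(g,\cQ)$ from $A$.

Let $\eps=e^{-\tau}$ and $T(u,\tilde c,\tau)=(ue^{\tau E},\eps^{k-1}\tilde c)$. Since $\Lambda$ is $G_0$-basic,
\begin{equation}\label{eq:T}
T^*\Theta_A=\vartheta+\langle y,\omega\rangle+\rho\,\Big\langle\tilde c,\ \mathbf a(ue^{\tau E})\Big(\sum_{j=0}^k\eps^{k-j}\omega_{-j}-\eps^{k-1}E\,d\eps\Big)\Big\rangle ,
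\end{equation}
where $y=\eps^{k-1}\Ad(e^{\tau E})\tilde c$ and $\vartheta$ is taken in the variable $y$. The last term is smooth up to $\eps=0$. Its restriction to $\eps=0$ involves only $\omega_{-k}$, so it equals $\langle z(u,\tilde c),\omega\rangle$, where $z(u,\tilde c)\in\fg_k^\setC$ is linear in $\tilde c$ and is $O(\rho)$.

\subsubsection*{The integrability condition}
In case (a), fix $c\in\hC$ and take $\tilde c=\eps c$. As $\eps\to0$, the forms \eqref{eq:T} converge smoothly on compact subsets of $\cF$ to $\omega_{c_k}$. Hence $(d\omega_{c_k})^{n+2}=0$.

In case (b), fix $c^+\neq0$. Let $\gamma\in\setC$ vary, with $c^-$ determined by the nullity of $c=c^++\gamma J+c^-$. Take $\tilde c=c^++\eps\gamma J+\eps^2c^-$. The limit on $\cF\times\setC$ is
$$\langle c^+_{k-1}+\gamma J_k+z(u,c^+),\omega\rangle .$$
Restrict it to the submanifolds on which $\gamma J_k+z(u,c^+)$ is constant. We get $(d\omega_y)^{n+2}=0$ for $y$ in a dense subset of $\ell_+$.

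The set of $y$ such that $(d\omega_y)^{n+2}$ vanishes on $\cF$ is algebraic, and invariant under $G_0$ and conjugation. It is therefore $G_0^\setC$-invariant, and in both cases it contains $Y$. By lemma \ref{lem:Y}, the flag structure is integrable.

\subsubsection*{Uniqueness}
We use Moser's method.

\begin{lemm}\label{lem:moser}
If $\theta_0$ and $\theta_1$ are homotopic twistor forms, there is a diffeomorphism $\Psi$ of $\hat Z$ near the boundary, commuting with $\setC^*$ and $\sigma$, such that $\Psi^*\theta_1=\theta_0$. In the charts of section \ref{sec:curves}, it differs from the identity by $O(\rho)$ in every $C^j$ norm.
\end{lemm}
\begin{proof}
Let $\tilde\theta$ be the homotopy, and $\theta_s$ its restriction to a slice. By (iii), the restriction of $i_{\partial_s}d\tilde\theta$ to the slice has zero product with $(d\theta_s)^{n+1}$, so it is of type $(1,0)$. Contraction with $d\theta_s$ is an isomorphism from real vectors to $(1,0)$-forms. So there is a unique real field $\partial_s+W_s$ in $\ker d\tilde\theta$. It also annihilates $\tilde\theta=i_{\mathbf e}d\tilde\theta$, so its flow preserves $\tilde\theta$. By (ii), the components of $W_s$ are smooth up to $\cB$ and vanish there. Hence the flow exists up to time one near $\cB$, and it has the stated properties.
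\end{proof}

Suppose now that the filling is analytic. Then $\mathbf a$ extends holomorphically to a complex neighbourhood of $\cB$, which we choose stable under $u\mapsto ue^{\tau E}$ for $\tau\geq0$. For $u$ near $\cB$, the path $u_s$ of section \ref{sec:tw} stays in this neighbourhood. We may therefore pull \eqref{eq:T} back by
$$(s,u,c)\mapsto\big(u_s,\tilde c(s,c),\tau(s)\big).$$
The result is $S^*\Lambda$ plus a term which is smooth up to $s=0$ and up to $\cB$, and which vanishes on $\cB$. It satisfies (iii) for $s>0$, being a pull-back of $\Theta_A$, and at $s=0$ by continuity. It is thus a homotopy of twistor forms.

At $s=1$ this homotopy gives $\Theta_A$. At $s=0$ it gives the pull-back of $\Lambda$ by $(u_0,y(0,c)+z)$, where $z=z(u_0,\tilde c(0,c))$. In case (a), $z=0$. In case (b), $y(0,c)+tz$ stays locally in $\ell_\pm\setminus\{0\}$ for $t\in[0,1]$, which provides a second homotopy removing $z$. In both cases, lemma \ref{lem:moser} identifies $\Theta_A$ with the form $\theta$ of lemma \ref{lem:theta}.

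Let $A_1$ be the connection obtained from $\theta$ by lemma \ref{lem:A}. We obtain a diffeomorphism, $O(\rho)$-close to the identity, which pulls $\Theta_{A_1}$ back to $\Theta_A$. It sends the fibres to $\sigma$-invariant curves which are holomorphic for $\Theta_{A_1}$ and close to fibres. Apply lemma \ref{lem:curves} to $\Theta_{A_1}$, for which $v_u=0$: these curves are fibres. So the diffeomorphism covers a map $\psi$ of $M$. On each fibre it preserves $\vartheta$ and commutes with $\setC^*$ and $\sigma$, so it acts by an element of $SO_3$. It therefore identifies the two connections, and $\psi$ is the required isometry.

\subsubsection*{Locally symmetric fillings}
If the flag structure is flat, the symmetric metric is locally an analytic filling. By uniqueness, every analytic filling is then locally symmetric.

Conversely, suppose that an analytic filling is locally symmetric, and work near a point of $\cB$. Choose an orthonormal frame which is analytic up to $\cB$ and equals the model frame there. The curvature tensor is parallel, so it stays in one orbit of the orthogonal group. This orbit contains its boundary value, which is the curvature of $G/K$. After an analytic change of frame, trivial on $\cB$, the curvature is constant. The Levi-Civita connection then takes its values in $\fk$. Adding the soldering form, we get a flat $\fg$-valued connection $\omega'=\omega+O(\rho)$ on $\cF$.

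The equation of parallel transport along $V_E=-\rho\partial_\rho$ has a regular singularity. A gauge transformation $\exp(\rho^jh)$ changes the coefficient of $\rho^j$ in $\omega'(V_E)$ by $[E,h]-jh$. So by a formal gauge transformation $1+O(\rho)$ we can arrange that
$$\omega'(V_E)=E+\nu,\qquad \nu=\sum_{j=1}^k\rho^j\nu_j,\quad\nu_j\in\fg_j .$$
This transformation converges, being a formal solution of a Fuchsian linear equation with analytic parameters.

Let $\xi\in\fg_{-i}$ with $i\geq0$, and let $w=\omega'(V_\xi)$. Since $[V_E,V_\xi]=-iV_\xi$, flatness gives
$$\rho\partial_\rho w\equiv(i+\ad E+\ad\nu)\,w\pmod{\fp}.$$
The lowest nonzero component $w_{-j}$ with $j\geq1$ is thus proportional to $\rho^{i-j}$. As $w=\xi+O(\rho)$, we find that $w\in\fp$ if $i=0$, and $w\in\xi+\fg_{>-i}$ if $i\geq1$.

Write locally $\omega'=f^{-1}df$ with $f$ valued in $G$. Then $fP$ descends to a map from an open set of $X$ to $G/P$. It preserves the filtrations, and it sends the frame $u$ to the frame defined by $f(u)$. So it is a local isomorphism of flag structures. Theorem \ref{th:main} is proved.

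\section{Examples}\label{sec:ex}

We use the following remark. On the annihilator of a subbundle $\mathcal D\subset TX\otimes\setC$ of corank $r$, the rank of $d\lambda$ at the value of a section $\beta$ is
\begin{equation}\label{eq:rank}
2r+\rank(d\beta|_{\mathcal D}).
\end{equation}

\begin{proof}[Proof of corollary \ref{co:ex}]
The four structures are flag structures of the indicated types \cite[chapter 4]{CS09}. Condition \eqref{eq:int} is empty if $\dim X+\dim_\setC Y<2n+4$. This covers the first case ($5+2<8$), the second ($6+3<10$), and the fourth, where $\dim X=n+2$ and $Y$ is the null cone.

In the third case the flag structures are the partially integrable almost CR structures. The cone $\cY$ is the union of the annihilators of $T^{0,1}$ and $T^{1,0}$, with the zero section removed. Here $r=n+1$. By \eqref{eq:rank}, integrability means that $T^{0,1}$ is involutive.
\end{proof}

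\begin{proof}[Proof of corollary \ref{co:fur}]
We are in case (b). We use the following results on the normal Cartan connection, see \cite[chapter 3]{CS09}. It is flat if its harmonic curvature vanishes. By Kostant's theorem, the components of the harmonic curvature are indexed by certain pairs $(i,j)$ of simple roots. The highest arguments of the component $(i,j)$ correspond to the roots $\alpha_i$ and $s_i\alpha_j$, and its homogeneity is
\begin{equation}\label{eq:kos}
(r_i+1)\deg\alpha_i+(r_j+1)\deg(s_i\alpha_j)-k,\qquad r_i=\langle\delta,\alpha_i^\vee\rangle .
\end{equation}
Only the components of positive homogeneity can occur.

\smallskip
\noindent\emph{The rigid cases.} Let $\fg$ be $\mathfrak{so}_{4,n}$ with $n\geq4$, or of type $F_4$, $E_6$, $E_7$, $E_8$. Then $\delta$ is a fundamental weight, whose node carries only simple edges. So \eqref{eq:kos} is at most $5-k$, while $k\geq5$. Every flag structure is flat, hence integrable.

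\smallskip
In the remaining cases, $\cY$ consists of the annihilators of one or two subbundles $\mathcal D=\ker\beta_0\cap\ker\beta_1$. Here $\beta_0$ and $\beta_1$ are the members of a local coframe which correspond to $\delta$ and $\delta-\alpha$. By \eqref{eq:rank}, integrability means that
\begin{equation}\label{eq:pencil}
(p\,d\beta_0+q\,d\beta_1)^n|_{\mathcal D}=0\quad\text{for all }p,q\in\setC .
\end{equation}
Give weight $j$ to the frame vectors coming from $\fg_{-j}$. On a pair of frame vectors, $d\beta_0$ vanishes if the total weight is less than $k$, and takes its flat value if the total weight is $k$. The same holds for $d\beta_1$, with $k-1$ in place of $k$. Since the flat structure is integrable, \eqref{eq:pencil} holds on any $2n$ vectors of total weight at most $n(k-1)$.

\smallskip
\noindent\emph{The cases $G_2$ and $\mathfrak{so}_{4,3}$.} In both cases $k=5$. For $G_2$ we have $n=2$, and the weights of $\mathcal D$ are $1,1,2,3$, with sum $7\leq8$. For $\mathfrak{so}_{4,3}$ we have $n=3$, and the weights are $1,1,1,2,2,3,3$, any six of which have sum at most $12$. So \eqref{eq:pencil} holds.

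\smallskip
\noindent\emph{The case $\mathfrak{su}_{2,2}$.} Here $k=3$ and the weights are $1,1,1,2$. By the same count, $(d\beta_0)^2$ and $d\beta_0\wedge d\beta_1$ vanish on $\mathcal D$. The two subbundles $\mathcal D$ are conjugate, so integrability reduces to
\begin{equation}\label{eq:su22}
\beta_0\wedge\beta_1\wedge(d\beta_1)^2=0 .
\end{equation}

\noindent\emph{The case $\mathfrak{su}_{2,n}$, $n\geq3$.} The simple roots of degree one are $\alpha_1,\alpha_2,\alpha_n,\alpha_{n+1}$, and $k=4$. The number \eqref{eq:kos} is positive only for the pairs $(2,1)$ and $(n,n+1)$. The corresponding components vanish when one argument lies in the root space of $-\alpha_1$ or of $-\alpha_{n+1}$. These root spaces span $(\fp'/\fp)^\setC$, where $\fp'$ is the stabilizer of an isotropic plane. By a theorem of \v Cap \cite[\S3.3]{Cap05}, if the harmonic curvature of a regular normal geometry vanishes on insertion of $\fp'/\fp$, then so does the full curvature.

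Let $\tilde\omega$ be the normal Cartan connection, and put $\Omega(y)=(d\langle y,\tilde\omega\rangle)^{n+2}$. By lemma \ref{lem:Y}, it suffices to show that $\Omega$ vanishes on $Y$. On $\ker\beta_0$ there are two frame vectors of weight 3 and $2n-3$ of weight 2, the others having weight 1. So $2n+2$ of them have total weight at most $4n+3<4(n+1)$. Hence $\beta_0\wedge(d\beta_0)^{n+1}=0$. As $\langle e_\delta,\tilde\omega\rangle$ is a multiple of $\beta_0$, it follows that $\Omega(e_\delta)=0$.

Now let $\xi$ be a root vector for $-\alpha_1$ or $-\alpha_{n+1}$. The curvature vanishes on $\xi$, so the Lie derivative of $\langle y,\tilde\omega\rangle$ along $\tilde\omega^{-1}(\xi)$ is $\langle[\xi,y],\tilde\omega\rangle$. Since $[\xi,[\xi,e_\delta]]=0$, the iterated Lie derivatives of $\Omega(e_\delta)$ are the derivatives at $t=0$ of the polynomial $\Omega(e_\delta+t[\xi,e_\delta])$. This polynomial is therefore zero, and $\Omega$ vanishes on $\ell_+\cup\ell_-=Y\cup\{0\}$.
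\end{proof}

\begin{proof}[Proof of theorem \ref{th:corner}]
Here $K_0$ is finite. Choose an analytic reduction $\cF'$ of $\cF$ to $K_0$, and give $\cF=\cF'\times(0,\infty)^2$ the corresponding flat connection. For $\gamma=a_1\alpha_1+a_2\alpha_2$, write $\rho^\gamma=\rho_1^{a_1}\rho_2^{a_2}$. If $\xi$ is a root vector for $-\gamma$, then $V_\xi$ is $\rho^\gamma$ times a vector field on $\cF'$. The fields $V_\xi$ for $\xi\in\fg_0$ are combinations of the $\rho_i\partial_{\rho_i}$.

The component of $\kappa$ which sends the root spaces of $-\gamma$ and $-\gamma'$ to that of $-\gamma''$ is $\rho^{\gamma+\gamma'-\gamma''}$ times a function on $\cF'$. It vanishes unless $\gamma\neq\gamma'$ and $\gamma''$ has smaller height than $\gamma+\gamma'$. The positive roots have coordinates
$$(1,0),\ (0,1),\ (1,1),\ (2,1),\ (3,1),\ (3,2),$$
and one checks on this list that $\gamma+\gamma'-\gamma''$ then has nonnegative coordinates, not both zero.

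Thus $(*)$ holds for $\overline\cF=\cF'\times[0,\infty)^2$, with $\cB$ the corner $\rho_1=\rho_2=0$. The flag structure is integrable by corollary \ref{co:fur}. So sections \ref{sec:tw} to \ref{sec:inv} give a quaternionic K\"ahler structure which is analytic near the corner and equals $(g_0,\cQ_0)$ on it. Since $X$ is compact, the theorem follows.
\end{proof}

\end{document}
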